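\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\RP}{\R\mathrm{P}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\eps}{\varepsilon}

\title{String Euler classes and an optimal Euclidean immersion of $\RP^{24}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\RP^{24}$ immerses in $\R^{38}$, which settles the smallest open case of the immersion problem for real projective spaces. More generally, we show that string bordism detects the complete obstruction to immersing $\RP^{8M+8}$ in $\R^{16M+6}$ or $\R^{16M+5}$ for $M\geq2$. This lets us determine the immersion dimension of $\RP^{8M+8}$ whenever the binary expansion of $M$ has one or two ones and $M+1$ is not a power of two.
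\end{abstract}

\maketitle

\section{Introduction}

Randall proved in \cite{Randall} that $\RP^n$ immerses in $\R^{2n-9}$ when $n$ is divisible by $8$ and is not a power of two. The first instance is an immersion of $\RP^{24}$ in $\R^{39}$. Work of Adem and Gitler \cite{AG63,AG64} rules out an immersion in $\R^{37}$, and the case of $\R^{38}$ has remained undecided. The least dimension $\Imm(\RP^n)$ of a Euclidean space in which $\RP^n$ immerses is known for all $n\leq23$, so this is the first gap in the tables \cite{Table,FTY}. A conjecture of Cadavid-Aguilar, Gonz\'alez and Guzm\'an-S\'aenz \cite[Conjecture 5.3]{CGG} predicts that there is no immersion in $\R^{38}$. We show that there is one.

By a theorem of Adem, Gitler and James \cite{AGJ}, it is enough to find a nowhere vanishing section of a certain bundle over $\RP^n\times\RP^n$. The only obstruction is an Euler class in stable cohomotopy. In Section \ref{sec:euler} we show that, in the cases we need, this class vanishes as soon as its image in string bordism does. In string bordism it can be expanded by the binomial theorem, and the main term is a multiple of one class carried by $\RP^8\times\RP^8$. We bound the order of that class in Section \ref{sec:order}, using octonion multiplication and a single surgery.

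The immersions are constructed in Section \ref{sec:imm}. Let $\alpha(M)$ be the number of ones in the binary expansion of $M$, and suppose that $M+1$ is not a power of two. We prove that $\RP^{8M+8}$ immerses in $\R^{16M+6}$, and in $\R^{16M+5}$ if $\alpha(M)\geq2$. Known nonimmersion theorems make this optimal when $\alpha(M)\leq2$. For example,
\[
\Imm(\RP^{24})=38,\quad \Imm(\RP^{40})=70,\quad \Imm(\RP^{48})=85,\quad \Imm(\RP^{56})=101.
\]
We know of no earlier improvement on Randall's bound for $\alpha(M)\leq 2$. For larger $\alpha(M)$ better immersions are sometimes known, see \cite{Table}.

The space $BO\langle8\rangle$ was used to construct immersions of projective spaces by Davis and Mahowald \cite{DM78}. The binomial expansion of an Euler class of degree $8$ is the method by which Bruner, Davis and Mahowald \cite{BDM,DM08} obtained nonimmersions from $\mathit{tmf}$. The new ingredients here are the completeness of the string obstruction (Lemma \ref{lem:detect}) and the bound on its order (Theorem \ref{thm:order}).

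\section{\label{sec:euler}Euler classes in string bordism}

Put $Y=\RP^\infty\times\RP^\infty$. Let $a$ and $b$ be the Hopf line bundles of the two factors, and let $c=a\otimes b$. For a virtual bundle $\xi$ we write $Y^\xi$ for the Thom spectrum, whose bottom cell lies in dimension $\operatorname{rank}\xi$. If $\zeta$ is a vector bundle with sphere bundle $S(\zeta)$, its zero section gives a map $\gamma_\zeta$ and a cofibre sequence
\begin{equation}\label{eq:gysin}
S(\zeta)^\xi\longrightarrow Y^\xi\xrightarrow{\ \gamma_\zeta\ }Y^{\xi+\zeta}.
\end{equation}
The homotopy and homology groups of $Y^\xi$ are modules over the stable cohomotopy ring $\pi^0(Y)$, and all maps in \eqref{eq:gysin} are linear. Reordering the summands of $\xi$ changes our identifications by units of this ring. We suppress these units, since they do not affect the order of an element.

The manifold $B=\RP^{r-1}\times\RP^{s-1}$ has stable tangent bundle $ra+sb-2$. It therefore has a fundamental class $[B]\in\pi_0(Y^{2-ra-sb})$.

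\begin{Defn}
For $r,s\geq1$ and $t\geq0$ we set
\[
w(r,s,t)=\gamma_c^{\,t}\,[\RP^{r-1}\times\RP^{s-1}]\ \in\ \pi_0\big(Y^{tc-ra-sb+2}\big).
\]
\end{Defn}

Geometrically, $w(r,s,t)$ is the normal bordism class of the zero set of a transverse section of $tc$ over $B$. A hyperplane is the zero set of a transverse section of the Hopf bundle, so
\begin{equation}\label{eq:rel}
\gamma_a w(r+1,s,t)=w(r,s,t),\qquad \gamma_a w(1,s,t)=0,
\end{equation}
and likewise for $b$. By definition $\gamma_c w(r,s,t)=w(r,s,t+1)$. We also have
\begin{equation}\label{eq:point}
2w(1,s,t)=0,\qquad 2w(r,1,t)=0.
\end{equation}
Indeed, $[\RP^0\times\RP^{s-1}]$ is an external product with the class of a point in $\pi_0((\RP^\infty)^{1-a})$, and this group is $\Z/2$ because $a$ is not orientable.

\begin{Prop}\label{prop:criterion}
Let $n\geq24$ and $k\geq2n-10$. If $w(n+1,n+1,k)=0$, then $\RP^n$ immerses in $\R^{k-1}$.
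\end{Prop}

\begin{proof}
Put $B=\RP^n\times\RP^n$ and $\xi=kc-TB$. The cofibre of $B^\xi\to Y^\xi$ has cells only in dimensions at least $(n+1)+(k-2n)\geq2$. Hence $\gamma_c^k[B]$ already vanishes in $\pi_0(B^\xi)$. Under Atiyah duality this element is the stable cohomotopy Euler class of $kc$ over $B$.

A bundle of rank $k$ over a finite complex of dimension less than $2k-2$ has a nowhere vanishing section if its stable cohomotopy Euler class is zero \cite[Part II, \S4]{CJ}. Since $2n<2k-2$, we get such a section of $kc$, that is, an embedding of $c$ in the trivial bundle $B\times\R^k$. The resulting map $B\to\RP^{k-1}$ pulls the Hopf bundle back to $a\otimes b$. Such a map is called axial. By \cite{AGJ}, an axial map $\RP^n\times\RP^n\to\RP^m$ with $m>n$ implies that $\RP^n$ immerses in $\R^m$.
\end{proof}

Let $E=M\mathit{String}=MO\langle8\rangle$ be the string bordism spectrum. The next lemma allows us to do all computations in $E$-homology. Its proof is in Section \ref{sec:proofs}.

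\begin{Lem}\label{lem:detect}
Let $n\equiv0\bmod8$, let $k=2n-9$ or $k=2n-10$, and put $\xi=kc-(n+1)(a+b)+2$. Then the Hurewicz map $\pi_0(Y^\xi)\to E_0(Y^\xi)$ is injective.
\end{Lem}

For every real line bundle $\ell$, the bundle $8\ell$ admits a string structure. To see this over $\RP^\infty$, note that $4\ell$ is spin and that $\frac{p_1}{2}(8\ell)=2\cdot\frac{p_1}{2}(4\ell)=0$ in $H^4(\RP^\infty;\Z)=\Z/2$. A string structure on a bundle $\zeta$ of rank $8$ gives an Euler class $e(\zeta)\in E^8(Y)$ and Thom isomorphisms $E_i(Y^{\xi+\zeta})\cong E_{i-8}(Y^\xi)$. These identify $\gamma_\zeta$ with multiplication by $e(\zeta)$.

As Davis and Mahowald point out in \cite{DM08}, one cannot simply assume that $e(8c)=e(8a)+e(8b)$. A weaker formula is enough for us.

\begin{Lem}\label{lem:add}
There are string structures on $8a$, $8b$ and $8c$ whose Euler classes $x$, $y$ and $z$ satisfy $z=y+fx$ for some $f\in E^0(Y)$.
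\end{Lem}

\begin{proof}
Choose any string structures on $8a$ and $8c$. Let $\Oc$ denote the octonions. Over $S(8a)$ the bundle $a\otimes\Oc$ has a tautological unit section, and multiplication by it is an isomorphism $b\otimes\Oc\to c\otimes\Oc$. We use it to transport the string structure of $8c$ to the restriction of $8b$ to $S(8a)$.

The map $S(8a)\to Y$ is $7$-connected, and the fibre of $BO\langle8\rangle\to BO$ has no homotopy above degree $3$. So this structure extends to a string structure on $8b$ over $Y$. With this choice $z-y$ restricts to zero on $S(8a)$. By the Gysin sequence of $8a$, it is a multiple of $x$.
\end{proof}

\section{\label{sec:order}The order of the obstruction over $\RP^8\times\RP^8$}

In this section $w(r,s,t)$ denotes the image of that class in $E$-homology.

For a line bundle $\ell$, let $\eps_\ell\in\pi^0(Y)$ be the class of the fibrewise self-map $-1$ of the one-point compactification of $\ell$. It satisfies $\eps_\ell^2=1$, it depends only on the isomorphism class of $\ell$, and it restricts to $-1$ on any space over which $\ell$ is trivial. If $m\ell$ is a summand of $\xi$, with $m\in\Z$, then the automorphism $-1$ of this summand acts on $Y^\xi$ as multiplication by $\eps_\ell^m$.

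\begin{Lem}\label{lem:signs}
Let $u\in E_*(Y^\xi)$.
\begin{enumerate}
\item If $u$ is in the image of $\gamma_\ell$, then $\eps_\ell u=u$.
\item If $\gamma_\ell u=0$, then $\eps_\ell u=-u$.
\item Suppose that $\xi=tc-ra-sb+2$ with $s$ and $t$ odd. If $u$ is in the image of $E_*(S(b)^\xi)$ or of $E_*(S(c)^\xi)$, then $\eps_au=-u$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The map $-1$ fixes the zero section.

(2) By \eqref{eq:gysin} the class $u$ comes from $S(\ell)$, over which $\ell$ is trivial.

(3) Write $Y=BV$ with $V=\{\pm1\}^2$. Then $\xi$ comes from a virtual representation of $V$, and $Y^\xi$ is the homotopy orbit spectrum of the corresponding sphere $S^\xi$. Since $V$ is abelian, the element $v=(1,-1)$ acts on $S^\xi$ by an equivariant map. The induced map of homotopy orbits is homotopic to the identity, because translation by $v$ on $EV$ is equivariantly homotopic to the identity. On the other hand, $v$ acts by $+1$ on $a$ and by $-1$ on $b$ and $c$. The induced map is therefore multiplication by $\eps_b^{-s}\eps_c^{t}=\eps_b\eps_c$. Hence $\eps_b\eps_cu=u$.

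Over $S(b)$ the bundle $b$ is trivial and $c\cong a$. Over $S(c)$ the bundle $c$ is trivial and $b\cong a$. In both cases $\eps_b\eps_c$ restricts to $-\eps_a$, so $-\eps_au=u$.
\end{proof}

The geometric input is the following lemma. It comes from the fact that $w(8,9,7)$ is represented by $\RP^8\#\RP^8$, with $b$ trivial on one summand and $c$ trivial on the other. We prove it in Section \ref{sec:proofs}.

\begin{Lem}\label{lem:split}
Let $\xi=7c-9a-9b+2$. There are classes $u_b,u_c\in E_0(Y^\xi)$, lying in the images of $E_0(S(b)^\xi)$ and $E_0(S(c)^\xi)$ respectively, such that
\[
w(8,9,7)=\gamma_a(u_b+u_c).
\]
\end{Lem}

\begin{Thm}\label{thm:order}
In string bordism, $2w(9,9,7)=0$ and $4w(9,9,6)=0$.
\end{Thm}

\begin{proof}
Put $w=w(9,9,7)$. By \eqref{eq:rel} we have $w=\gamma_aw(10,9,7)$, so $\eps_aw=w$ by Lemma \ref{lem:signs}(1). Now write
\[
w=(w-u_b-u_c)+u_b+u_c.
\]
By \eqref{eq:rel} and Lemma \ref{lem:split}, the first term is killed by $\gamma_a$. Parts (2) and (3) of Lemma \ref{lem:signs} show that $\eps_a$ acts by $-1$ on each of the three terms. Thus $w=-w$.

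Next put $u=2w(9,9,6)$. Then $u=\gamma_c(2w(9,9,5))$ and $\gamma_cu=2w(9,9,7)=0$. Parts (1) and (2) of Lemma \ref{lem:signs} give $u=\eps_cu=-u$.
\end{proof}

\section{\label{sec:imm}Construction of the immersions}

\begin{Thm}\label{thm:main}
Let $M$ be a positive integer such that $M+1$ is not a power of two.
\begin{enumerate}
\item $\RP^{8M+8}$ immerses in $\R^{16M+6}$.
\item If $\alpha(M)\geq2$, then $\RP^{8M+8}$ immerses in $\R^{16M+5}$.
\end{enumerate}
\end{Thm}

\begin{proof}
Put $n=8M+8$, so that $n\geq24$. Let $t=7$ in case (1) and $t=6$ in case (2). Then $k=16M+t$ equals $2n-9$ or $2n-10$. By Proposition \ref{prop:criterion} and Lemma \ref{lem:detect}, it is enough to show that $w(n+1,n+1,k)$ vanishes in $E$-homology.

Let $\mu$ be the image of $w(n+1,n+1,t)$ in $E$-homology, and take the string structures of Lemma \ref{lem:add}. Our class is $\gamma_c^{16M}\mu$. Under the Thom isomorphism it corresponds to
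\begin{equation}\label{eq:binom}
z^{2M}\mu=\sum_{j=0}^{2M}\binom{2M}{j}f^j\,x^jy^{2M-j}\mu .
\end{equation}
In the same way $x^jy^l\mu$ corresponds to $\gamma_a^{8j}\gamma_b^{8l}\mu$. By \eqref{eq:rel}, this is zero if $j$ or $l$ exceeds $M+1$, and otherwise it is $w(n+1-8j,\,n+1-8l,\,t)$. So only three terms of \eqref{eq:binom} can be nonzero.

For $j=M\pm1$, the class $x^jy^{2M-j}\mu$ corresponds to $w(1,17,t)$ or $w(17,1,t)$. It is killed by $2$ according to \eqref{eq:point}. The coefficient $\binom{2M}{M\pm1}$ is odd exactly when the binary expansions of $M+1$ and $M-1$ have no common nonzero digit, and this happens only if $M+1$ is a power of two. Hence both terms vanish.

For $j=M$, the class $x^My^M\mu$ corresponds to $w(9,9,t)$. The coefficient $\binom{2M}{M}$ is divisible by $2^{\alpha(M)}$. It is thus divisible by $2$ in case (1) and by $4$ in case (2), so this term vanishes by Theorem \ref{thm:order}.
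\end{proof}

We compare this with two known nonimmersion results. The first, due to Adem and Gitler \cite{AG63,AG64} (see also \cite{Table}), is that $\RP^{2^i+5}$ does not immerse in $\R^{2^{i+1}+5}$ for $i\geq3$. The same then holds for $\RP^{2^i+8}$, which contains it. The second is that $\RP^{8M+8}$ does not immerse in $\R^{16M+4}$ when $\alpha(M)=2$. This is the case $h=1$ of the theorem of Bruner, Davis and Mahowald \cite{BDM}, whose proof is completed in \cite[Theorem 1.1]{DM08}. Together with Theorem \ref{thm:main} they give:

\begin{Cor}\label{cor:exact}
For every $i\geq4$ we have $\Imm(\RP^{2^i+8})=2^{i+1}+6$. If $\alpha(M)=2$ and $M\neq3$, then $\Imm(\RP^{8M+8})=16M+5$. In particular,
\[
\Imm(\RP^{24})=38.
\]
\end{Cor}

Farber, Tabachnikov and Yuzvinsky \cite{FTY} showed that $\Imm(\RP^n)$ equals the reduced topological complexity of $\RP^n$ for $n\neq1,3,7$. Corollary \ref{cor:exact} therefore also computes the topological complexity of these spaces.

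\section{\label{sec:proofs}Proofs of Lemmas \ref{lem:detect} and \ref{lem:split}}

\subsection{Proof of Lemma \ref{lem:detect}}

For $d=9,10$, put $\xi_d=(2n-d)c-(n+1)(a+b)+2$ and $X_d=\Sigma^dY^{\xi_d}$. The spectrum $X_d$ has its bottom cell in dimension $0$. We have to show that $\pi_d(X_d)\to E_d(X_d)$ is injective.

The bundle $\xi_9$ is orientable and $\xi_{10}$ is not. After inverting $2$, the spectrum $X_9$ therefore becomes the sphere spectrum and $X_{10}$ becomes contractible. Since $\pi_9^s$ is a $2$-group, both groups $\pi_d(X_d)$ are $2$-groups, and we may localize at $2$.

Let $\overline E$ be the cofibre of the unit $S^0\to E$. In degrees $0<i<12$, the group $H^i(BO\langle8\rangle;\Z/2)$ is $\Z/2$ for $i=8$ and zero otherwise \cite{Stong}. So $\overline E$ has one cell in dimension $8$, and its other cells have dimension at least $12$. The map $\pi_{d+1}(X_d\wedge S^8)\to\pi_{d+1}(X_d\wedge\overline E)$ is consequently onto. By the long exact sequence of the cofibration, the kernel of the Hurewicz map is
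\begin{equation}\label{eq:kernel}
\theta\cdot\pi_{d-7}(X_d),
\end{equation}
where $\theta\in\pi_7^s$ is the attaching map of the $8$-cell.

We examine $\pi_{d-7}(X_d)$ with the Atiyah--Hirzebruch spectral sequence. Recall that $d_2\colon E^2_{p,1}\to E^2_{p-2,2}$ is dual to $\Sq^2$, and that $d_2\colon E^2_{p,0}\to E^2_{p-2,1}$ is reduction mod $2$ followed by the dual of $\Sq^2$. In each case $U$ will denote the mod $2$ Thom class.

\medskip
($d=9$) We claim that $\pi_2(X_9)=0$. Let $g=w_1(a)$ and $h=w_1(b)$. The coefficients of $a$, $b$ and $c$ in $\xi_9$ are all congruent to $-1$ modulo $8$. In degrees less than $8$, its total Stiefel--Whitney class is thus
\[
\big((1+g)(1+h)(1+g+h)\big)^{-1}.
\]
Hence $\Sq^1U=0$ and $\Sq^2U=qU$, where $q=g^2+gh+h^2$. It follows that $\Sq^2(lU)=lqU$ for every $l\in H^1(Y;\Z/2)$. There are three terms of total degree $2$.
\begin{itemize}
\item The group $E^2_{2,0}=H_2(Y;\Z)=\Z/2$ is generated by $\RP^1\times\RP^1$, on which $q$ evaluates to $1$. So $d_2$ is injective on it.
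\item The group $E^2_{1,1}=H_1(Y;\Z/2)$ is the image of $d_2$. Indeed, the cap products of $q$ with the integral cycles $\RP^3\times\mathrm{pt}$ and $\mathrm{pt}\times\RP^3$ are its two generators.
\item The group $E^2_{0,2}=\Z/2$ is the image of $d_2$, since $q\neq0$.
\end{itemize}
This proves the claim, so \eqref{eq:kernel} is zero.

\medskip
($d=10$) We claim that $\pi_3(X_{10})$ is generated by the image of $\pi_3^s$ on the bottom cell. Since $\xi_{10}+c=\xi_9$, the sequence \eqref{eq:gysin} gives a cofibre sequence
\[
Z\longrightarrow X_{10}\longrightarrow\Sigma X_9,\qquad Z=\Sigma^{10}S(c)^{\xi_{10}}.
\]
We have just seen that $\pi_3(\Sigma X_9)=0$, so it suffices to prove the claim for $Z$.

The space $S(c)$ is homotopy equivalent to $\RP^\infty$. Over it $c$ is trivial, while $a$ and $b$ are both the Hopf bundle. Thus $Z$ is, up to suspension, the Thom spectrum of $-2(n+1)$ times the Hopf bundle. If $g$ generates $H^1(\RP^\infty;\Z/2)$, then
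\[
\Sq^1U=0,\qquad \Sq^2U=g^2U,\qquad \Sq^2(gU)=g^3U.
\]
The groups $E^2_{3,0}$, $E^2_{2,1}$ and $E^2_{1,2}$ all have order $2$. The formula for $\Sq^2U$ shows that $d_2$ is injective on $E^2_{2,1}$. The formula for $\Sq^2(gU)$ shows that $d_2$ is injective on $E^2_{3,0}$, and also that $d_2\colon E^2_{3,1}\to E^2_{1,2}$ is onto. In total degree $3$ only $E^2_{0,3}$ can contribute, which proves the claim.

At the prime $2$, the groups $\pi_3^s$ and $\pi_7^s$ are generated by the Hopf maps $\nu$ and $\sigma$, and $\sigma\nu=0$ \cite{Toda}. Hence \eqref{eq:kernel} is zero in this case as well. \qed

\subsection{Proof of Lemma \ref{lem:split}}

The virtual bundle $\xi+a=7c-8a-9b+2$ has rank $-8$. So $E_0(Y^{\xi+a})$ is the bordism group of closed $8$-manifolds $N$ with a map $N\to Y$ and a string structure on $TN+\xi+a$. We first find a representative of $w(8,9,7)$.

Write the points of $\RP^7\times\RP^8$ as $([p],[s:q])$, where $p,q\in\Oc$ and $s\in\R$. The bilinear map
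\[
(p,(s,q))\longmapsto\operatorname{Im}(\overline p\,q)\in\operatorname{Im}\Oc\cong\R^7
\]
defines a section of $7c$. For fixed $p\neq0$ it is a surjective linear function of $(s,q)$, with kernel $\R\oplus\R p$. The section is therefore transverse to zero, and $w(8,9,7)$ is represented by
\[
N=\{([p],[s:q]) : q\in\R p\}
\]
with some string structure on $TN+\xi+a$.

Cut $N$ into the two pieces
\[
N_b=\{|q|\leq|s|\},\qquad N_c=\{|q|\geq|s|\}.
\]
The vector $q/s\in\R p$ identifies $N_b$ with the unit disc bundle of $a$ over $\RP^7$. The linear functional on $\R p$ sending $q$ to $s$ identifies $N_c$ with the unit disc bundle of $a^*\cong a$. Each piece is thus $\RP^8$ with an open disc removed, and their common boundary is $S^7$. On $N_b$ the map $(s,q)\mapsto s$ trivializes $b$. On $N_c$ the map $(s,q)\mapsto q$ is an isomorphism $b\to a$, so $c$ is trivial there. The bundle $a$ is nontrivial on both pieces.

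Now do surgery on the separating $S^7$. Up to homotopy, the trace is obtained from $N$ by attaching an $8$-cell. The map to $Y$ extends over it because $\pi_7(Y)=0$. The string structure extends because the fibre of $BO\langle8\rangle\to BO$ has no homotopy above degree $3$. We obtain
\[
w(8,9,7)=[\widehat N_b]+[\widehat N_c],
\]
where $\widehat N_b$ and $\widehat N_c$ are copies of $\RP^8$. On both of them $a$ is the nontrivial line bundle, and for $\ell=b,c$ the bundle $\ell$ is trivial on $\widehat N_\ell$. Hence $\widehat N_\ell\to Y$ lifts to $L=S(\ell)$, and $[\widehat N_\ell]$ is the image of a class $v_\ell\in E_0(L^{\xi+a})$.

It remains to show that $v_\ell$ is in the image of $\gamma_a$. The sphere bundle of $a$ over $L$ is the universal cover of $Y$, which is contractible. The analogue of \eqref{eq:gysin} over $L$ therefore gives an exact sequence
\[
E_0(L^\xi)\xrightarrow{\ \gamma_a\ }E_0(L^{\xi+a})\xrightarrow{\ \partial\ }\pi_8(E).
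\]
The map $\partial$ sends a manifold to its double cover determined by $a$, with the induced string structure. For $v_\ell$ this double cover is $S^8$. Every string structure on $S^8$ extends over the $9$-disc, again because the fibre of $BO\langle8\rangle\to BO$ has no homotopy above degree $3$. So $\partial v_\ell=0$, and $v_\ell=\gamma_a\widetilde u_\ell$ for some $\widetilde u_\ell\in E_0(L^\xi)$. The images $u_b$ and $u_c$ of $\widetilde u_b$ and $\widetilde u_c$ in $E_0(Y^\xi)$ have the required properties. \qed

\end{document}
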